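\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fZ}{\mathfrak Z}
\newcommand{\Tk}{T_{\mathrm{kin}}}
\newcommand{\nin}{n_{\mathrm{in}}}
\newcommand{\app}{{\mathrm{app}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title[The wave kinetic equation beyond the parabolic scaling]{Derivation of the wave kinetic equation at and beyond the parabolic scaling law}
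\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the kinetic limit of the cubic nonlinear Schr\"odinger equation on flat tori of size $L$ in dimension $d\geq3$, with nonlinearity of strength $\alpha=L^{-\gamma}$. On almost every flat torus we derive the wave kinetic equation for all $1<\gamma<d/2$. Earlier derivations at the kinetic timescale required $\gamma\leq1$. For $\gamma=1$ we identify the limit on \emph{every} flat torus. It is the wave kinetic equation exactly when the torus is irrational, and an explicit equation with memory when the torus is rational. The results hold for as long as the limit equation has a regular solution.
\end{abstract}
\maketitle

\section{Introduction}

Wave turbulence theory predicts that the energy spectrum of a large, weakly nonlinear wave system with random phases obeys a kinetic equation. The prediction concerns a double limit, in which the size $L$ of the system grows and the strength $\alpha$ of the nonlinearity vanishes. Its validity depends on the scaling law $\alpha=L^{-\gamma}$. For the cubic nonlinear Schr\"odinger equation it was established by Deng and Hani, first for $\gamma=1$ on generic rectangular tori and for short kinetic times \cite{DH21}, and later for $\gamma<1$ and for long times \cite{DH23a,DH23b}.

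At $\gamma=1$ the kinetic time $\alpha^{-2}$ reaches the parabolic time $L^2$, and the arithmetic of the torus starts to matter. This paper treats the range $\gamma\geq1$.

\subsection{Statement of the main results}
\subsubsection{The microscopic system}
Let $d\geq3$. A flat torus is described by a positive definite symmetric matrix $Q$, and rectangular tori correspond to diagonal $Q$. We call $Q$ \emph{rational} if it is a real multiple of an integer matrix, and \emph{irrational} otherwise. Put
\[
\la k,\ell\ra=k\cdot Q\ell,\qquad \Delta=\frac1{2\pi}\sum_{i,j}Q_{ij}\partial_i\partial_j,\qquad e(x)=e^{2\pi ix},\qquad \Z^d_L=L^{-1}\Z^d.
\]
On $(\R/L\Z)^d$ we consider
\begin{equation}\label{nls}\tag{NLS}
(i\partial_t-\Delta)u+\alpha|u|^2u=0,\qquad u=L^{-d/2}\sum_{k\in\Z_L^d}\widehat u(t,k)e(k\cdot x),
\end{equation}
with data $\widehat u(0,k)=\sqrt{\nin(k)}\,g_k$. Here $\nin\geq0$ is a Schwartz function and the $g_k$ are independent standard complex Gaussians. We set $\alpha=L^{-\gamma}$ and $\Tk=1/(2\alpha^2)$. For diagonal $Q$ and $\gamma=1$ this is the problem of \cite{DH21}, up to the normalization of $u$.

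\subsubsection{The kinetic equations}
Define
\[
\cS_v(f_1,f_2,f_3)(k)=\frac12\int_{\R^{2d}}e(-v\la x,y\ra)f_1(k+x)f_2(k+x+y)f_3(k+y)\,dx\,dy,
\]
and let $\cT=\int_\R\cS_v\,dv$ and $\cT_+=\int_0^\infty\cS_v\,dv$. Thus $\cT$ is the usual integral of $f_1(k_1)f_2(k_2)f_3(k_3)$ against the Dirac masses that express conservation of momentum and energy. Put
\[
\cL(R,F)=-\cT(R,\overline F,F)+\cT(F,\overline R,F)-\cT(F,\overline F,R),
\]
and define $\cL_+$ in the same way from $\cT_+$. The wave kinetic equation is
\begin{equation}\label{wke}\tag{WKE}
\partial_tn=\cK(n):=\cT(n,n,n)+\cL(1,n)\,n,\qquad n(0)=\nin.
\end{equation}

Rational tori require a second equation. For $u\in\R$, let $\omega(u)$ be the reciprocal of the index of $\{x\in\Z^d:uQx\in\Z^d\}$ in $\Z^d$, with $1/\infty=0$. If $Q$ is irrational then $\omega=\mathbf 1_{\{0\}}$. If $Q$ is an integer matrix then $\omega$ is supported on $\mathbb Q$, and $\omega(a/q)\sim q^{-d}$ for reduced fractions. So $\omega$ is locally summable in all cases. The \emph{kinetic equation with memory} is
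\begin{equation}\label{mke}\tag{MKE}
\begin{aligned}
R(t,s)&=1+\int_s^t\Big\{\cL_+(1,F(t',t'))R(t',s)\\
&\qquad\qquad+\sum_{0<u<t'-s}\omega(u)\,\cL(R,F)(t',t'-u)\,R(t'-u,s)\Big\}dt',\\
F(t,s)&=R(t,0)\overline{R(s,0)}\,\nin\\
&\qquad+\sum_u\omega(u)\int R(t,t')\overline{R(s,t'-u)}\,\cT(F,\overline F,F)(t',t'-u)\,dt'.
\end{aligned}
\end{equation}
Here $R(t,s)$, for $s\leq t$, and $F(t,s)=\overline{F(s,t)}$ are functions of $k\in\R^d$. The last integral is over $0\leq t'\leq t$ and $0\leq t'-u\leq s$.

Fix a smooth partition of unity $\chi_c=\chi(\cdot-c)$, $c\in\Z^d$, with $\chi$ compactly supported. Define spaces $\cA$ and $\cB$ by
\[
|f|_c=\big\|\la\xi\ra^{d+2}\widehat{\chi_cf}\big\|_{L^1},\qquad \|f\|_\cA=\sum_c\la c\ra^{d+1}|f|_c,\qquad\|f\|_\cB=\sup_c|f|_c.
\]
Then $\cB$ is an algebra, and $\cA$ is an ideal of $\cB$ that contains the Schwartz class. A solution is \emph{regular} if $n$ and $F$ are continuous with values in $\cA$, and $R$ is continuous with values in $\cB$. Both equations have unique regular solutions for short times; see Section \ref{secreg}.

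\subsubsection{The main results}

\begin{thm}\label{main}
Let $d\geq3$, and let $\fZ$ be the Lebesgue null set of matrices in Lemma \ref{generic}. Assume that either
\begin{enumerate}
\item $1<\gamma<d/2$ and $Q\notin\fZ$, or
\item $\gamma=1$ and $Q$ is irrational.
\end{enumerate}
Let $n$ be a regular solution of \eqref{wke} on an arbitrary interval $[0,\tau_*]$, and let $A>0$. For large $L$, \eqref{nls} has a smooth solution on $[0,\tau_*\Tk]$ with probability at least $1-L^{-A}$, and
\begin{equation}\label{limit}
\lim_{L\to\infty}\ \sup_{t\in[0,\tau_*]}\ \sup_{k\in\Z^d_L}\big|\E|\widehat u(t\Tk,k)|^2-n(t,k)\big|=0.
\end{equation}
The expectation is restricted to the event that the smooth solution exists.
\end{thm}

\begin{thm}\label{main2}
Let $d\geq3$ and $\gamma=1$, and let $Q$ be rational. If $(R,F)$ is a regular solution of \eqref{mke} on $[0,\tau_*]$, then the conclusions of Theorem \ref{main} hold with $F(t,t,k)$ in place of $n(t,k)$. As $t\to0$ we have, in $\cA$,
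\begin{equation}\label{defect}
F(t,t)-n(t)=D(t)\big(\cK(\nin)+O(t)\big),\qquad D(t)=\sum_{0<|u|<t}\omega(u)(t-|u|)>0.
\end{equation}
Hence \eqref{limit} fails for every $\tau_*>0$ whenever $\cK(\nin)\not\equiv0$.
\end{thm}

The last condition holds for $\nin=e^{-\la k,k\ra}$. Indeed, the integrand of $\cK(\nin)(0)$ is $n_1n_3(1-n_1)(1-n_3)$, where $n_j=\nin(k_j)$. So the hypothesis on $Q$ in Theorem \ref{main}(2) is necessary and sufficient. On the square torus $D(t)$ is of order $t^d$.

\subsection{Comments on the theorems}
\subsubsection{Background work}
Lukkarinen and Spohn \cite{LS} reached the kinetic time for a lattice equation at equilibrium. For \eqref{nls} out of equilibrium, the works \cite{BGHS,CG1,DH19} treated times shorter than $\Tk$ by a power of $L$, and \cite{DH21} reached $\delta\Tk$. The strongest earlier result is \cite{DH23b}. It covers the lifespan of \eqref{wke} for $\gamma<1$, and for $\gamma=1$ on rectangular tori that satisfy a genericity condition.

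For $\gamma>1$ the closest work is that of Collot and Germain \cite{CG2}. They recognized that generic non-rectangular tori have better counting estimates than rectangular ones. For almost every $Q$ near the identity, they controlled the solution up to time $L^{-\varepsilon}\min(\Tk,L^d)$, and they posed the kinetic limit for generic dispersion relations as an open question. Theorem \ref{main}(1) answers it for quadratic dispersion relations and $\gamma<d/2$. To our knowledge, no derivation at the kinetic timescale was known for any $\gamma>1$.

That exact resonances obstruct \eqref{wke} on rational tori is discussed in \cite{CG2,DH19,DH21}. Theorem \ref{main2} proves this at $\gamma=1$ and identifies the limit. The dichotomy between rational and irrational $Q$ parallels the quantitative Oppenheim conjecture \cite{EMM}.

\subsubsection{On scaling laws and the shape of the torus}
The range $\gamma<d/2$ was proposed in \cite{DH21,DH23a} for generic \emph{rectangular} tori. We obtain that range for generic flat tori, among which the rectangular ones form a null set. The rectangular case with $\gamma>1$ is not settled here. If $Q$ is diagonal and $h$ is a coordinate vector, then $\la h,y\ra=0$ has about $L^{d-1}$ integer solutions of size $L$. This exceeds the bound that we need by a factor $L^{\gamma-1}$.

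We also make no claim for $\gamma\geq d/2$. Unlike \cite{DH21}, we treat only Gaussian data and give no rate in \eqref{limit}.

\subsection{A high-level sketch of the proof}
The leading Feynman diagrams, called regular couples in \cite{DH21}, are not evaluated one by one. At finite $L$ their sum solves a closed system for two-time functions. This system is Kraichnan's direct interaction approximation \cite{Kr}; see also \cite{DELRV}. It converges to \eqref{mke} (Section \ref{secreg}).

The other diagrams are written with the solution of that system on their edges (Section \ref{secdiag}). We sum out their long chains and ladders, with factorial gains and with no smallness assumption on $\tau_*$ (Section \ref{secchain}). What remains gains a power of $L$ for each vertex (Section \ref{seccount}). This plan, the cancellation in chains, and the use of bridges and bad vectors in the counting are due to Deng and Hani \cite{DH21}. The idea of cutting vertices comes from \cite{DH23a}. We prove the versions that we need, using an algorithm with only three kinds of steps.

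To reach long times we multiply the nonlinearity by a complex coupling $z(t,w)$. It is chosen so that the two-time system stays bounded for $|w|\leq1$, and so that $z(t,\rho)=1$ for some $\rho<1$. The expansion of the solution in powers of $w$ then gives an accurate approximation at $w=\rho$. Re-expansion after a conformal map is a classical device, and the logarithmic map that we use appears in Barvinok's interpolation method \cite{Bar}. Section \ref{secend} passes to the true solution.

\section{Basic setup}\label{secsetup}

Throughout, either $\gamma=1$ and $Q$ is arbitrary, or $1<\gamma<d/2$ and $Q\notin\fZ$. We fix a regular solution $(R_\infty,F_\infty)$ of \eqref{mke} on $[0,\tau_*]$, and prove \eqref{limit} with $F_\infty(t,t)$ in place of $n(t)$. This covers Theorem \ref{main}. Indeed, when $\omega=\mathbf 1_{\{0\}}$, a solution of \eqref{wke} yields the solution
\[
R_\infty(t,s)=\exp\int_s^t\cL_+(1,n(t'))\,dt',\qquad F_\infty(t,s)=R_\infty(t,s)n(s)\qquad(s\leq t),
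\]
because $2\,\mathrm{Re}\,\cL_+(1,n)=\cL(1,n)$.

\subsection{Preliminary reductions}
Set
\[
T=L^{2\gamma-2},\qquad b=L^{d-\gamma},\qquad \epsilon_{xy}=1-\mathbf 1_{x=0}-\mathbf 1_{y=0}.
\]
Let $[f]$ denote the mean of $f$ over the torus, and write
\begin{equation}\label{phys}
e^{-2i\alpha[|u|^2]t}u=W=L^{-d/2}\sum_ka_k(t/\Tk)\,e(k\cdot x+t\la k,k\ra).
\end{equation}
Then $(i\partial_t-\Delta)W+\alpha(|W|^2-2[|W|^2])W=0$. Equivalently, on $[0,\tau_*]$,
\begin{equation}\label{akeq}
\partial_ta_k=\cC(a)_k:=\frac i{2b}\sum_{x,y\in\Z^d}\epsilon_{xy}\,e(-tT\la x,y\ra)\,a_{k+x/L}\,\overline{a_{k+(x+y)/L}}\,a_{k+y/L}.
\end{equation}

\subsection{Notations and arithmetic estimates}
Below, $\kappa\in(0,\kappa_0]$ is a small parameter, $p\geq1$ is an integer, and $L$ is large in terms of all fixed parameters. The constants $C,c,\kappa_0$ do not depend on $L,\kappa,p$ or the size of a diagram. We write $\|\cdot\|$ for the distance to the integer lattice when the argument is a vector or a number. Define
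\[
\Phi(u)=L^{-d}\#\{x\in\Z^d:|x|\leq L,\ \|uTQx\|\leq 1/L\},
\]
\[
\theta=\tfrac12+\tfrac\gamma d\in\big(\tfrac{2\gamma}d,1\big),\qquad\mu(u)=L^{2\gamma}\Phi(u)^\theta.
\]
Note that $L^{-d}\leq\Phi\lesssim1$. Splitting into boxes and taking differences gives, for all $y_0,\xi\in\R^d$,
\begin{equation}\label{cover}
L^{-d}\sum_{|y-y_0|\lesssim L}\big\la L\|uTQy-\xi/L\|\big\ra^{-d-1}\lesssim\Phi(u).
\end{equation}
The next proposition is proved in Appendix \ref{secapp}.

\begin{prop}\label{arith}
Fix $\tau>0$.

\emph{(1)} We have $\int_{|u|\leq\tau}\mu\lesssim1$.

\emph{(2)} For each $\delta>0$ there are a finite set $U\subset\{\omega>0\}$ and a number $K$ such that, for large $L$, the integral of $L^{2\gamma}\Phi$ over $\{|u|\leq\tau:\mathrm{dist}(u,U)>KL^{-2\gamma}\}$ is at most $\delta$.

\emph{(3)} There is $\eta>0$ with the following property. Let $M=L^{C\kappa}$, and let $x,y,h$ range over integer vectors of size $O(L^{1+\kappa})$. Uniformly in $\Gamma\in\R$ and $y_0\in\R^d$,
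\begin{align}
\#\{(x,y):|T\la x,y\ra-\Gamma|\leq2\}&\leq Mb^2,\label{c3}\\
\#\{y:|T\la y,y-y_0\ra-\Gamma|\leq2\}&\leq bL^{-\eta},\label{c2s}\\
\#\{y:|T\la h,y\ra-\Gamma|\leq2\}&\leq\begin{cases}bL^{-\eta},&h\notin\fB\cup\{0\},\\ Mb,&h\in\fB.\end{cases}\label{c2t}
\end{align}
Here $\fB=-\fB$ is a set of at most $bL^{-\eta}$ nonzero vectors, and $\fB=\varnothing$ if $\gamma>1$.
\end{prop}

\subsection{The ansatz and the key estimates}
Let $\psi_0\in C_c^\infty(\R^d)$, with $0\leq\psi_0\leq1$, equal $1$ on the unit ball. Put $n^\flat=\nin\,\psi_0(k/L^{\kappa/2})^2$ and $N=\lfloor(\log L)^2\rfloor$.

In Section \ref{seccoupling} we construct a number $\rho\in(0,1)$ and a function $z(t,w)$, both independent of $L$ and $\kappa$. The function is smooth in $t$ and analytic near $\{|w|\leq1\}$, with real Taylor coefficients, and
\begin{equation}\label{zprop}
|z|\leq2,\qquad z(t,0)=0,\qquad z(t,\rho)=1.
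\end{equation}
Treating $w$ as a real formal variable, let $\sum_na^{(n)}w^n$ be the power series solution of
\[
\partial_ta=z(t,w)\,\cC(a),\qquad a_k(0)=\sqrt{n^\flat(k)}\,g_k.
\]
Let $\sum_n\cU^{(n)}(t,s)w^n$, $s\leq t$, be the propagator of the linearized equation, which is $\R$-linear. Define $W^{(n)}$ from $a^{(n)}$ by \eqref{phys}, and put
\[
a^\app=\sum_{n\leq N}\rho^na^{(n)},\qquad W^\app=\sum_{n\leq N}\rho^nW^{(n)},\qquad\cU^\app=\sum_{n\leq N}\rho^n\cU^{(n)}.
\]
For $n\leq N$, $a^{(n)}$ is supported in $|k|\leq L^\kappa$. Let $P$ be the projection to frequencies $|k|\leq L^{\kappa_0/2}$.

\begin{prop}\label{key}
Uniformly in $n\leq N$ and in all time, space and frequency variables,
\begin{gather}
\E|a^\app_k(t)|^2=F_\infty(t,t,k)+o(1),\label{key1}\\
\E|W^{(n)}(t,x)|^{2p}\leq L^{C\kappa p},\label{key2}\\
\E\|P\cU^{(n)}(t,s)\|_{\ell^2\to\ell^2}^2\leq L^C.\label{key3}
\end{gather}
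\end{prop}

\section{Regular diagrams: the two-time system}\label{secreg}

\subsection{Trilinear estimates}
Let $\psi\in C_c^\infty(\R^d)$ and $x_0,y_0\in\R^d$. Define
\[
S(u,\xi)=\sup_{\xi'}\Big|L^{-2d}\sum_{x,y}\epsilon_{xy}^2\,\psi\big(\tfrac{x-x_0}L\big)\psi\big(\tfrac{y-y_0}L\big)\,e\big(-uT\la x,y\ra+\tfrac{\xi\cdot x+\xi'\cdot y}L\big)\Big|.
\]
Replacing $\epsilon_{xy}^2$ by $1$ costs $O(L^{-d})$. Poisson summation in $x$ then bounds the sum by the left side of \eqref{cover}. Therefore
\begin{equation}\label{expsum}
\sup_\xi S(u,\xi)\lesssim\Phi(u),\qquad\int_{[0,L]^d}S(u,\xi)\,d\xi\lesssim1.
\end{equation}
For $k\in\R^d$ put
\[
\cT^L_u(f_1,f_2,f_3)(k)=\frac1{2b^2}\sum_{x,y}\epsilon_{xy}^2\,e(-uT\la x,y\ra)f_1\big(k+\tfrac xL\big)f_2\big(k+\tfrac{x+y}L\big)f_3\big(k+\tfrac yL\big).
\]

\begin{lem}\label{tri}
The operator $\cT_u^L$ maps $\cA^3$ to $\cA$. It takes values in $\cB$ if two arguments are in $\cA$ and one is in $\cB$. Both norms are $\lesssim L^{2\gamma}\Phi(u)\lesssim\mu(u)$. The same holds for $\cS_v$, with norm $\lesssim\la v\ra^{-d}$. If $\omega(u_0)>0$, then for fixed arguments
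\[
L^{-2\gamma}\cT^L_{u_0+vL^{-2\gamma}}\longrightarrow\omega(u_0)\cS_v
\]
in each seminorm $|\cdot|_c$, locally uniformly in $v$.
\end{lem}

\begin{proof}
Localize $f_j$ by $\chi_{c_j}$. The output is then supported in $c_1-c_2+c_3+O(1)$. We may also insert cutoffs that restrict $x/L$ to $c_2-c_3+O(1)$ and $y/L$ to $c_2-c_1+O(1)$. Write each $\chi_{c_j}f_j$ as a Fourier integral in a variable $\xi_j$. The output becomes a superposition of the waves $e((\xi_1+\xi_2+\xi_3)\cdot k)$, with coefficients $O(L^{2\gamma}\Phi(u))$ by \eqref{expsum}. Summing over the $c_j$ gives both bounds. For $\cS_v$, the corresponding integral in $(x,y)$ is $O(\la v\ra^{-d})$.

By these bounds it suffices to prove the convergence for $f_j\in C_c^\infty$. Split $x$ and $y$ into residue classes modulo a denominator of $u_0Q$. Each class gives a Riemann sum, which converges together with its derivatives in $k$. The mean of $e(-u_0\la x,y\ra)$ over the classes is $\omega(u_0)$.
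\end{proof}

\subsection{The system and its stability}
We use several copies of $[0,\tau_*]$, called \emph{branches}, each with its own complex coupling $z(t)$, $|z|\leq2$. A time variable carries a branch label. The relation $s<t$ means that $s$ is earlier than $t$ on the same branch. The unknown is $X=(R^+,R^-,F)$, where $R^\pm(t,s)$ is defined for $s\leq t$, and $F(t,s)$ for any two times on any two branches. With $F^+(t,s)=F(t,s)$ and $F^-(t,s)=F(s,t)$, the system is
\begin{equation}\label{dia}
\begin{aligned}
R^\pm(t,s)&=1+\iint_{s<s'<t'<t}\Sigma^\pm(t',s')R^\pm(s',s),\\
F(t,s)&=R^+(t,0)R^-(s,0)\,n^\flat+\iint_{t'<t,\ s'<s}R^+(t,t')R^-(s,s')\Pi(t',s').
\end{aligned}
\end{equation}
Here, with all functions evaluated at $(t,s)$ and with $u=t-s$,
\begin{align*}
\Pi&=z(t)z(s)\,\cT^L_u(F^+,F^-,F^+),\\
\Sigma^\pm&=z(t)z(s)\big\{-\cT^L_{\pm u}(R^\pm,F^\mp,F^\pm)+\cT^L_{\pm u}(F^\pm,R^\mp,F^\pm)-\cT^L_{\pm u}(F^\pm,F^\mp,R^\pm)\big\}.
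\end{align*}
Let $\|X\|_t$ be the supremum of $\|R^\pm\|_\cB$ and $\|F\|_\cA$ over times at most $t$, and let $\|X\|=\|X\|_{\tau_*}$.

\begin{lem}\label{stab}
Suppose that $\|X_0\|\leq M_0$, and that $X_0$ satisfies \eqref{dia} up to an error of norm $\delta\leq\delta_0(M_0)$. Then \eqref{dia} has a unique bounded solution $X$, and $\|X-X_0\|\leq C(M_0)\delta$. The solution depends analytically on $z$.

The first time derivatives of $R^\pm$ and $F$ are $O(1)$ in $\cB$ and $\cA$ respectively. Their mixed derivatives $\partial_t\partial_s$ are $O(1+\mu(t-s))$.
\end{lem}

\begin{proof}
Let $\Psi$ be the map that updates $R^\pm$ by the first equation, and then updates $F$ by the second, using the new $R^\pm$. By Lemma \ref{tri} and Proposition \ref{arith}(1), on bounded sets
\[
\|\Psi X-\Psi X'\|_t\leq C\int_0^t\|X-X'\|_{t'}\,dt'.
\]
Hence $\|\Psi^{j+1}X_0-\Psi^jX_0\|\leq C\delta(C\tau_*)^j/j!$. This gives existence and the stated bound, and uniqueness follows from the same inequality. The iterates are polynomials in $z$ and converge uniformly for nearby $z$, which gives analyticity.

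The first equation says that $R^\pm$ is the resolvent of a Volterra kernel. So we also have $R^\pm(t,s)=1+\iint_{s<s'<t'<t}R^\pm(t,t')\Sigma^\pm(t',s')$. Differentiating this identity and \eqref{dia} gives the bounds on the derivatives.
\end{proof}

Since $\omega$ is locally summable, the same iteration gives local existence and uniqueness for \eqref{mke}. For \eqref{wke} these follow directly from Lemma \ref{tri}.

\subsection{The limit $L\to\infty$}
\begin{prop}\label{conv}
Take one branch and $z=1$. For large $L$, \eqref{dia} has a solution $X_L=(R_L^+,R_L^-,F_L)$ with $\|X_L\|\lesssim1$, and $F_L\to F_\infty$ uniformly in $\cA$.
\end{prop}

\begin{proof}
Consider one of the double integrals in \eqref{dia}, with $F=F_\infty$. Suppose the factors $R^\pm$ are bounded in $\cB$ and converge to continuous limits in each $|\cdot|_c$, uniformly in time. By Proposition \ref{arith}(2), up to an arbitrarily small error we may restrict to $t'-s'=u_0+vL^{-2\gamma}$ with $u_0\in U$ and $|v|\leq K$. Lemma \ref{tri} then shows that the integral converges to the corresponding term of \eqref{mke}, in each $|\cdot|_c$ and uniformly in time. In the first equation only $v>0$ occurs at $u_0=0$, which produces $\cT_+$. In the second equation the convergence also holds in $\cA$, because $\nin$ and $F_\infty$ can be approximated in $\cA$, uniformly in time, by functions with a fixed compact support.

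Now solve the first equation alone, with $F=F_\infty$. Use the norm $\sup e^{-\lambda(t-s)}\|R^\pm(t,s)\|_\cB$. The integral is a quadratic map of norm $O(1/\lambda)$, since $(t'-s')+(s'-s)=t'-s$. For large $\lambda$, the Picard iterates starting from $1$ thus converge geometrically, uniformly in $L$. The same is true for the first equation of \eqref{mke}.

Applying the previous paragraph to each iterate, we see that the solution $\widetilde R^\pm$ is bounded in $\cB$ and converges to $(R_\infty,\overline{R_\infty})$ in each $|\cdot|_c$. So $(\widetilde R^+,\widetilde R^-,F_\infty)$ satisfies \eqref{dia} up to $o(1)$, and Lemma \ref{stab} applies.
\end{proof}

\begin{proof}[Proof of \eqref{defect}]
Let $(R_0,F_0)$ solve \eqref{mke} with $\omega$ replaced by $\mathbf 1_{\{0\}}$, so that $F_0(t,t)=n(t)$. Up to time $t$, the terms with $u\neq0$ have size $O(D(t))$. By Gronwall's inequality the two solutions differ by $O(D(t))$. Their integrals with $u=0$ therefore differ by $O(tD(t))$.

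Since $R=1+O(t)$ and $F=\nin+O(t)$, we get
\[
R(t,0)-R_0(t,0)=\tfrac12D(t)\big(\cL(1,\nin)+O(t)\big).
\]
The terms with $u\neq0$ in $F(t,t)$ sum to $D(t)(\cT(\nin,\nin,\nin)+O(t))$. Inserting both in the second equation gives \eqref{defect}. Finally $D(t)>0$, because $\omega>0$ on a dense set.
\end{proof}

\subsection{The choice of coupling}\label{seccoupling}
\begin{prop}\label{coupling}
There are $\rho$ and $z$ as in \eqref{zprop} such that, if branch $j$ carries the coupling $z(\cdot,w_j)$, then \eqref{dia} has a solution that is analytic for $|w_j|\leq1$ and bounded uniformly in $L$.
\end{prop}

\begin{proof}
Suppose first that branch $j$ carries the coupling $\mathbf 1_{[0,t_j]}$. Then \eqref{dia} is solved by $X_L$, with each time $t$ on branch $j$ replaced by $\min(t,t_j)$. Changing the couplings by $\delta$ in $L^1_t$, while keeping $|z|\leq2$, produces an error $O(\delta)$. By Lemma \ref{stab} it is enough to arrange that, for each $|w|\leq1$, the function $z(\cdot,w)$ is within a fixed small $\delta$ of some $\mathbf 1_{[0,t_w]}$ in $L^1$.

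Let $\sigma(x)=(1+e^{-Jx})^{-1}$ and
\[
Z(t,\zeta)=\frac{\sigma(\zeta\tau_*-t)-\sigma(-t)}{\sigma(\tau_*-t)-\sigma(-t)}.
\]
For $\zeta\in[0,1]$ we have $0\leq Z\leq1$. For large $J$, $Z(\cdot,\zeta)$ is within $\delta/2$ of $\mathbf 1_{[0,\zeta\tau_*]}$ in $L^1$. Fix such a $J$. By continuity, the required properties hold for all $\zeta$ in a complex neighborhood of $[0,1]$. The map
\[
\varphi(w)=\frac{\log(1-\rho w)}{\log(1-\rho^2)}
\]
sends $\{|w|\leq1\}$ into this neighborhood when $\rho$ is close to $1$. It satisfies $\varphi(0)=0$ and $\varphi(\rho)=1$. Take $z(t,w)=Z(t,\varphi(w))$.
\end{proof}

\section{The diagram expansion}\label{secdiag}

We use the response field notation of \cite{MSR}. Write $a^+=a$ and $a^-=\overline a$. Consider the expectation of a product of factors, each on its own branch. A factor is either $a_k^\zeta(t)$, or an entry $\partial a_k^\zeta(t)/\partial a_\ell^{\zeta'}(s)$ of the propagator. Each factor supplies an external \emph{field leg} with sign $\zeta$, time $t$ and momentum $k$. An entry of the propagator also supplies an external \emph{response leg} with sign $-\zeta'$, time $s$ and momentum $\ell$.

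A \emph{diagram} $G$ has $V$ labeled vertices, each with two labeled legs of either sign. All legs, including the external ones, are paired into edges that join opposite signs. A \emph{decoration} assigns momenta in $\Z^d_L$ to the edges, so that at each vertex $v$ the minus legs carry $k,\,k+(x+y)/L$ and the plus legs carry $k+x/L,\,k+y/L$, for some $k,x,y$. Put $\epsilon_v=\epsilon_{xy}$ and $\Omega_v=-T\la x,y\ra$. Then $\Omega_v/\Tk$ is the signed sum of $\la k_e,k_e\ra$ over the four legs.

At each vertex choose one response leg, and call the other three field legs. If the response leg has sign $\pm$, the vertex contributes
\[
\mp\frac{i}{4b}\,z(t_v)\,\epsilon_v\,e(t_v\Omega_v).
\]
An edge joining a plus leg at time $t$ to a minus leg at time $s$ contributes one of the following, evaluated at its momentum:
\begin{itemize}
\item $F(t,s)$, if both are field legs;
\item $R^+(t,s)\mathbf 1_{s<t}$, if only the minus leg is a response leg;
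\item $R^-(s,t)\mathbf 1_{t<s}$, if only the plus leg is a response leg;
\item $0$, if both are response legs.
\end{itemize}
Let $A_G$ be the product of all these factors, integrated over the $t_v$ and summed over decorations and choices of response legs. In a nonzero term the response leg of each vertex leads to a later time, at its \emph{parent}. Hence the $R$-edges form a forest rooted at the external field legs, and this forest determines the branch of each vertex.

A \emph{melon} is a pair of vertices joined by three edges. The next lemma is a form of the skeleton decomposition of \cite{DH21}.

\begin{lem}\label{skeleton}
As a formal power series in the couplings, the expectation equals $\sum_GA_G/V!$. The sum is over diagrams without melons, and $(R^\pm,F)$ is the solution of \eqref{dia}.
\end{lem}

\begin{proof}
Duhamel iteration and Wick's formula give the sum over all diagrams, with $R^\pm=1$ and $F=n^\flat$. The factor $1/(4b)$ accounts for the two choices of a response leg of given sign.

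Delete a melon and splice its two outer edges. Distinct melons are disjoint, so such deletions commute, and repeating them leads to a unique diagram without melons. The diagrams with a given reduction are obtained by inserting in each edge, independently, a diagram that reduces to a single edge. Such an insertion is a sequence of melons whose three inner edges carry insertions of the same kind.

In each melon of the sequence at least one outer leg is a response leg, since otherwise the $R$-edges contain a cycle. Melons with one such leg sum to $\Sigma^\pm$, and those with two sum to $\Pi$. In both cases the coefficient is $2(2b)^{-2}$, where the $2$ counts the ways of matching two legs of equal sign. An insertion in an $R$-edge is a sequence of factors $\Sigma^\pm$. An insertion in an $F$-edge is one factor $n^\flat$ or $\Pi$, with such a sequence on each side. These recursions are \eqref{dia}, whose formal solution is unique.
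\end{proof}

From now on $(R^\pm,F)$ is the analytic solution of Proposition \ref{coupling}, and every edge factor is multiplied by $\psi_0(k/L^\kappa)$. This preserves the bounds of Lemma \ref{stab}.

\begin{prop}\label{diagbound}
Sum over connected diagrams without melons, with $2p$ external legs and $1\leq V\leq(\log L)^3$. Uniformly in $|w_j|\leq1$ and in the external times,
\[
\sum_{\text{external momenta}}\ \sum_G\frac{|A_G|}{V!}\leq L^{dp+C\kappa p}.
\]
If $p=1$, then also $\sum_G|A_G|/V!\leq L^{-c}$ for each value of the external momentum.
\end{prop}

This is proved in Sections \ref{secchain} and \ref{seccount}.

\begin{proof}[Proof of Proposition \ref{key}]
Consider a Taylor coefficient of degree at most $N$ in each $w_j$. It involves only $O(pN)$ vertices of the Duhamel expansion. For products of the $a_k^\pm$, all momenta are then $O(pNL^{\kappa/2})$. So the cutoffs and the restriction on $V$ do not change this coefficient. The same holds for entries of $P\cU$, if the cutoffs are placed at $L^{\kappa_0}$. We may therefore apply Cauchy's estimates on the unit polydisk to the truncated sums.

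With two factors $a^+_k(t)$ and $a_k^-(t)$, the diagram with $V=0$ contributes $F(t,t,k)$, evaluated between the two branches. Hence $\E\,a_k^{(n)}\overline{a_k^{(n')}}$ is the coefficient of $w_1^nw_2^{n'}$ in this bounded analytic function, up to $O(L^{-c})$. Multiply by $\rho^{n+n'}$ and sum. At $w_1=w_2=\rho$ both couplings equal $1$, so we obtain $F_L(t,t,k)+O(L^{-c}+\rho^N)$. Proposition \ref{conv} now gives \eqref{key1}.

Next, $\E|W^{(n)}|^{2p}$ is at most $L^{-dp}$ times the absolute sum, over all momenta, of moments with $2p$ factors. Diagrams factor over their connected components. A component with $2p'$ external legs contributes at most $L^{dp'+C\kappa p'}$, and this is also true of a single edge. This gives \eqref{key2}. The same argument with four external legs bounds the Hilbert--Schmidt norm in \eqref{key3}.
\end{proof}

\section{Non-regular diagrams I: chains and ladders}\label{secchain}

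\subsection{The reduced diagram}
Fix $G$ as in Proposition \ref{diagbound}, and direct each edge from its plus leg to its minus leg.

A \emph{chain} is a sequence of distinct vertices in which neighbors are joined by two edges of opposite directions. A \emph{ladder} is a sequence of disjoint double edges, called \emph{rungs}, in which neighbors are joined by two \emph{rails}. These are edges of opposite directions with no common endpoint. By conservation of momentum, the two joining edges have the same momentum difference $h/L$ all along a chain or ladder. We call $h$ the \emph{gap}.

Let $q_0=\lceil1/(1-\theta)\rceil$. A maximal ladder $D_0,\dots,D_{q+1}$ is \emph{long} if $q\geq q_0$. A maximal chain $v_0,\dots,v_{q+1}$ is \emph{long} if $q\geq2$ and $\gamma=1$.

Long chains and long ladders are pairwise disjoint. Indeed, no vertex of a long ladder lies on a second double edge, so such a ladder does not meet a long chain. A vertex of a chain, or a rung, has only four outer legs, so overlapping chains or overlapping ladders continue one another. They cannot close up, since $G$ is connected and has external legs.

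Split $A_G$ according to which long ladders have gap zero. For each resulting part $A_{G,H}$, form the \emph{reduced diagram} $H$ as follows.
\begin{itemize}
\item In a long chain, contract $v_1,\dots,v_q$ to one \emph{chain vertex}.
\item In a long ladder of gap zero, contract $D_1,\dots,D_q$ to one \emph{ladder vertex}.
\end{itemize}
The other vertices are \emph{ordinary}. A ladder vertex has four distinct neighbors. The contractions create no new multiple edges, so $H$ has no melon.

A decoration of $H$ is \emph{admissible} if all momenta are $O(L^\kappa)$, the ladder vertices have gap zero, and the uncontracted long ladders have nonzero gap. Given real numbers $\Gamma_v$, assign weights to the vertices:
\begin{itemize}
\item an ordinary vertex has weight $\mathbf 1_{|\Omega_v-\Gamma_v|\leq1}|\epsilon_v|$;
\item a chain vertex has weight $\mathbf 1_{|\Omega_v-\Gamma_v|\leq1}$ if its gap is nonzero or its four momenta agree, and weight $0$ otherwise;
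\item a ladder vertex has weight $bL^{-d}$.
\end{itemize}
Let $\cN(H)$ be the sum, over admissible decorations with given external momenta, of the product of the weights.

\begin{prop}\label{reduce}
Suppose that $H$ has $V_0$ vertices, and that the contracted parts have lengths $q_1,q_2,\dots$. Then
\[
|A_{G,H}|\leq\frac{C^{V+p}(\log L)^{CV_0}}{\prod_i\lceil q_i/2\rceil!}\Big(b^{-V_0}\sup_{(\Gamma_v)}\cN(H)+L^{-V_0}\Big).
\]
The bound remains true if $|A_{G,H}|$ and $\cN(H)$ are both summed over the external momenta.
\end{prop}

The proof occupies the rest of this section. We fix the response legs, at a cost of $4^V$, except for one sum that is kept in Section \ref{subchain}.

\subsection{Ladders}
Consider a contracted ladder. Let $t_j,t_j'$ be the times on $D_j$, and let $k_j$ be the common momentum of the rails from $D_j$ to $D_{j+1}$. Fix these times for $1\leq j\leq q$, and fix $k_0=k$ and $k_q=k'$. Let $J$ be the sum, over the other momenta, of the product of the factors of $D_1,\dots,D_q$ and of the rails between them. We claim that
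\begin{equation}\label{ladder}
|J|\leq C^qL^{-d}\prod_{j=1}^q\mu(t_j-t_j').
\end{equation}

The two vertices of $D_j$ carry the same four momenta, with opposite signs. Write these as $k_{j-1}+L^{-1}\{0,x_j,y_j,x_j+y_j\}$, where $L(k_j-k_{j-1})$ is $x_j$ or $x_j+y_j$. The rung then contributes $\epsilon_{x_jy_j}^2e(\pm(t_j-t_j')T\la x_j,y_j\ra)$, times a factor $O(b^{-2})$.

Localize each inner edge by some $\chi_c$. Insert the resulting cutoffs on $x_j$ and $y_j$, and write the localized edge factors as Fourier integrals. Impose the last condition by
\[
\mathbf 1_{k_q=k'}=L^{-d}\int_{[0,L]^d}e(\xi\cdot(k_q-k'))\,d\xi.
\]
The sum over all $(x_j,y_j)$ now factors. It is bounded by
\[
C^qL^{-d}\int_{[0,L]^d}\prod_{j=1}^qL^{2\gamma}S\big(\pm(t_j-t_j'),\xi+\xi_j\big)\,d\xi,
\]
with shifts $\xi_j$ that do not depend on $\xi$. Each function $S$ is $L$-periodic in $\xi$. By \eqref{expsum}, its $L^q_\xi$ norm is $\lesssim\Phi^{1-1/q}\lesssim\Phi^\theta$. H\"older's inequality gives the right side of \eqref{ladder}, multiplied by the seminorms $|\cdot|_c$ of the edge factors.

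It remains to sum over the localizations. An $F$-edge has the summable bound $\la c\ra^{-d-1}$. Once the $F$-edges are localized, go up the forest from its leaves. By conservation of momentum, each $R$-edge has $O(1)$ possible localizations. This proves \eqref{ladder}.

Now follow parents from a vertex of the middle rung. The path visits at least $\lceil q/2\rceil$ rungs before it leaves $D_1,\dots,D_q$, and times increase along it. Select one vertex of the path on each of these rungs, and any one vertex on each other rung. Integrate the unselected times against $\mu$, and then the selected ones. We obtain
\begin{equation}\label{ladder2}
\int|J|\prod_jdt_j\,dt_j'\leq\frac{C^q}{\lceil q/2\rceil!}\cdot b^{-1}\cdot bL^{-d}.
\end{equation}

\subsection{Chains}\label{subchain}
Here $\gamma=1$, so $T=1$ and $b=L^{d-1}$. Let $k_j$ and $k_j+h/L$ be the momenta between $v_j$ and $v_{j+1}$. Fix $h,k_0,k_q$, which belong to the decoration of $H$. Use the variables $t=t_{v_1}$ and $u_j=t_{v_j}-t_{v_{j+1}}$, $1\leq j<q$. The phases of $v_1,\dots,v_q$ multiply to
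\[
e(t\Omega_v)\prod_{j=1}^{q-1}e(\pm u_jL\la h,k_j-k_q\ra),
\]
where $v$ is the chain vertex. We keep one factor $b^{-1}$ for $v$, and assign one to each of the $q-1$ inner double edges.

Suppose that $h\neq0$, and ignore the factors $\epsilon_{v_j}$ for the moment. The sum over each $k_j$ has the form $b^{-1}\sum_ke(\pm u_jL\la h,k\ra)f(k)$. Here $f$ is a product of two edge factors, at least one of which is an $F$. By Poisson summation and Lemma \ref{stab}, this sum and its $t$-derivative are bounded by a constant times
\[
m_h(u_j),\qquad m_h(u)=L\big\la L\|uQh\|\big\ra^{-d-1}.
\]
Using the largest coordinate of $Qh$, we find $\int_0^\delta m_h\lesssim\delta+|h|^{-1}$.

Suppose the double edge joins a vertex at time $s'$ to its parent at time $t'$. We sum over the two choices of the response leg within this double edge. They have opposite signs. Up to a sign and the cutoffs, $f$ becomes
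\[
R^+(t',s',k+h/L)\,F(s',t',k)-F(t',s',k+h/L)\,R^-(t',s',k).
\]
This vanishes when $t'=s'$ and $h=0$. So its derivatives of order at most $d+1$ are $O(|t'-s'|+|h|/L)$ in $L^1_k$. The bound $m_h$ thus improves to
\[
\widetilde m_h(u)=m_h(u)\min(1,|u|+|h|/L),\qquad\int_0^\delta\widetilde m_h\lesssim\delta+L^{-1}\quad(\delta\leq\tau_*).
\]

Now expand the product of the factors $\epsilon_{v_j}=1-\mathbf 1_{k_j=k_{j-1}}$. A run of $i\geq1$ indicators identifies $i+1$ of the variables $k_j$. If these are all inner variables, their sum is $\lesssim C^ib^{-i-1}L^d\leq C^i$. If one of them is $k_0$ or $k_q$, no sum remains. If $h=0$, all the $k_j$ must agree, and again no sum remains. Hence every term obeys the same bounds once $1$ is added to $m_h$ and $\widetilde m_h$, and we may take both to be $1$ when $h=0$.

Two neighbors cannot be parents of each other. So all inner double edges but at most one join a vertex to its parent, and times are monotone on each side of the exception. For the other indices, $\sum|u_j|\leq2\tau_*$. We may therefore insert the factor $e^q\prod e^{-q|u_j|/2\tau_*}$. Moreover
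\[
\int_{|u|\leq\tau_*}e^{-q|u|/2\tau_*}(1+\widetilde m_h(u))\,du\lesssim q^{-1}+L^{-1}\lesssim q^{-1}.
\]
A $t$-derivative spoils the improved bound for at most one more index. In conclusion, the contracted part contributes $b^{-1}e(t\Omega_v)\,I(t,u)$, where
\begin{equation}\label{chain}
\int\|I(\cdot,u)\|_{BV}\,du\leq C^qq^{3-q}\leq\frac{C^q}{\lceil q/2\rceil!}.
\end{equation}
The $BV$ norm includes the supremum norm. If $h=0$, then $I=0$ unless $k_0=k_q$.

\subsection{The remaining time integrals}
Fix the decoration of $H$, the inner times of the ladders and the variables $u$ of the chains. One time $t_v$ remains for each ordinary or chain vertex. Extend $R^\pm(t,s)$ by $1$ for $t<s$. By Lemma \ref{stab} and the fundamental theorem of calculus, $R^\pm$ and $F$ are superpositions of indicator functions of rectangles, with total mass $O(1)$.

Hence the integrand is $e(\sum t_v\Omega_v)$ times a superposition of indicator functions of sets
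\[
E=\{t_v\in I_v\text{ for each }v,\quad t_v-t_{v'}\in I_e\text{ for each edge }e=vv'\},
\]
where $I_v$ and $I_e$ are intervals of bounded length. By \eqref{ladder2} and \eqref{chain}, after integration in the fixed variables the mass of this superposition is at most $C^{V+p}b^{-V_0}/\prod_i\lceil q_i/2\rceil!$, times the weights of the ladder vertices.

Replace each $\mathbf 1_{I_e}$ by its Fej\'er mean with frequencies at most $\Lambda=\exp((\log L)^5)$. The mean takes values in $[0,1]$, and the $L^1$ error is $O(\Lambda^{-1/2})$. Fourier inversion gives
\[
\Big|\int_Ee\Big(\sum_vt_v\Omega_v\Big)\Big|\leq C^{V_0}\int_{|\lambda_e|\leq\Lambda}\prod_e\la\lambda_e\ra^{-1}\prod_v\Big\la\Omega_v+\sum_{e\sim v}\pm\lambda_e\Big\ra^{-1}d\lambda+C^{V_0}\Lambda^{-1/2}.
\]
The right side does not depend on $E$. Since $|\Omega_v|\leq L^C$, we can split the range of each $\Omega_v$ into unit intervals at a cost of $C\log L$. Each $\lambda_e$ integral costs $C\log\Lambda$. The last term is negligible, because there are at most $L^{C(V_0+p)}$ decorations. Summing over decorations proves Proposition \ref{reduce}. \qed

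\section{Non-regular diagrams II: counting estimates}\label{seccount}

In this section $V$ is the number of vertices of $H$, and $\chi=V-p+1$ is its cycle rank.

\begin{prop}[Rigidity]\label{rigid}
Uniformly in the $\Gamma_v$ and the external momenta,
\begin{equation}\label{rig1}
\cN(H)\leq M^{CV}b^\chi L^{Cp-cV}.
\end{equation}
If $p=1$, the term $Cp$ may be omitted. Moreover,
\begin{equation}\label{rig2}
\sum_{\text{external momenta}}\cN(H)\leq M^{C(V+p)}b^VL^{dp}.
\end{equation}
\end{prop}

\subsection{The steps and the algorithm}
We fix the momenta successively, and delete an edge once its momentum is fixed. External edges are deleted from the start. Degrees refer to the remaining graph. The momentum on a bridge is determined by the deleted edges, so we delete all bridges at the start and after each step.

A \emph{step} deletes the remaining edges at one or two vertices. We always take the first available kind of step in this list:
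\begin{itemize}
\item[(X)] a vertex of degree $2$;
\item[(Y)] two vertices of degree $3$ joined by a double edge;
\item[(S)] a vertex of degree $3$.
\end{itemize}
Since $H$ is connected and has external edges, some step is available until no edge remains. The three kinds lower the cycle rank by $1$, $2$ and $2$. Parallel edges are always deleted together. So a chain vertex has even degree, and can only undergo an X-step, with one of its two double edges already fixed.

Fix one run of the algorithm. It does not depend on the decoration. The vertex of an X-step, or the pair of vertices of a Y-step, is called a \emph{cell}. Let $Z$ be the set of cells. A cell has two \emph{old} outer legs, fixed before its step, and two \emph{new} outer legs.

Given a decoration, a cell is \emph{bad} if its old legs have opposite signs, with momentum difference $h/L$, and one of the following holds:
\begin{itemize}
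\item it is an ordinary or chain vertex, and $h\in\fB$;
\item it is a ladder vertex, and its old legs lead to the same rung, so that $h=0$;
\item it is a Y-cell, and $h=0$.
\end{itemize}

\begin{lem}\label{local}
Sum the weights of the vertices of a step over the momenta fixed in that step. The result is $\lesssim Mb$ for an X-step, and $\lesssim Mb^2$ for a Y- or S-step. For a cell that is not bad, there is an additional factor $L^{-\eta}$.
\end{lem}

\begin{proof}
At ordinary and chain vertices, the bounds for X- and S-steps are \eqref{c3}--\eqref{c2t}. In the remaining case $h=0$, all four momenta must agree. At a ladder vertex at most one momentum is free, so the sum is $\lesssim Mb$. In an X-step that is not bad, none is free.

The vertices of a Y-cell are ordinary, so the bound $Mb^2$ is \eqref{c3}. Suppose the cell is not bad. Adding its two resonance conditions gives a condition of the form \eqref{c2s} or \eqref{c2t} on the new outer legs. These therefore have at most $Mb$ choices. For each choice, the double edge has at most $bL^{-\eta}$ choices, unless the two outer momenta at the first vertex differ by an element of $\fB/L$. That happens for at most $bL^{-\eta}$ choices of the new legs, and then the double edge has at most $Mb$ choices.
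\end{proof}

We also use graphs with \emph{passive} vertices. A passive vertex has one incoming and one outgoing edge, whose momenta differ by a prescribed vector. It has no other constraint. Consider a connected graph of this kind, with fixed external edges and cycle rank $\chi'$. Each bridgeless component with an edge has a vertex that has lost a leg, and this vertex cannot be passive. So X- and S-steps at non-passive vertices suffice. Provided the double edges at chain vertices are intact, Lemma \ref{local} bounds the weighted count by
\begin{equation}\label{basic}
(CM)^{V}b^{\chi'}.
\end{equation}

To prove \eqref{rig2}, join $p-1$ pairs of external edges of opposite directions at passive vertices. The new graph has cycle rank $V$. The prescribed differences and the remaining external momenta have at most $(CL^{1+\kappa})^{dp}$ choices. Now apply \eqref{basic}.

\subsection{The number of cells}
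\begin{lem}\label{many}
We have $V\leq C(|Z|+p)$. If $\chi>0$, then $Z\neq\varnothing$.
\end{lem}

\begin{proof}
Let $x,y,s$ be the numbers of steps of each kind. Call a component of the remaining graph \emph{live} if it has an edge. Consider a step in a live component, and contract each component that it leaves behind. The deleted edges, including the bridges, then form a connected bridgeless graph. It is a cycle for an X-step. For a Y- or S-step it is a theta graph, that is, two branch points joined by three paths. So each new component loses at most three edges, and an X-step isolates only vertices of degree $2$.

At a Y- or S-step no vertex has degree $2$, so the interior points of the three paths are live components. In a Y-step the branch points are the two vertices of the cell. In an S-step one branch point is the vertex of the step. If the other is an isolated vertex, then two of the paths have interior points, because no Y-step was available. Thus an S-step always leaves a live component, and leaves at least two if it isolates another vertex. It follows that the last step is not an S-step, and that at most $x+y$ S-steps isolate another vertex.

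After the initial deletion of bridges, let $\partial K\geq2$ be the number of deleted legs at a component $K$. Then $\sum_K(\partial K-2)=2p-2$. So at most $p$ vertices are isolated initially, and $K$ has at most $1+(\partial K-2)/2$ vertices of degree $2$. In any component with a vertex of degree $2$, the next step is an X-step. Hence at most $3x+p$ vertices ever have degree $2$.

Since $x+2y+2s=\chi$, the number of vertices that undergo no step is $V-x-2y-s=s+p-1$. We have shown that it is at most $p+(3x+p)+(x+y)$. So $s\leq C(x+y+p)$, and the lemma follows.
\end{proof}

\subsection{Cutting the bad cells}
For $B\subset Z$, let $\cN_B$ be the part of $\cN(H)$ in which $B$ is the set of bad cells. Assume that $\cN_B\neq0$. Lemma \ref{local} gives
\begin{equation}\label{bd1}
\cN_B\leq(CM)^Vb^\chi L^{-\eta|Z\setminus B|}.
\end{equation}

To \emph{cut} a bad cell, replace it by two passive vertices, one joining its old legs and one joining its new legs. For a Y-cell this removes the double edge. Cut every cell of $B$ in $H$, and call the resulting components \emph{pieces}. Let $\mathcal G$ be the directed graph on the pieces that has one arc for each cell of $B$, from its old half to its new half. It is connected. Let $r$ be its cycle rank. We claim that
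\begin{equation}\label{bd2}
\cN_B\leq(CM)^{2V}b^\chi L^{-\eta r}.
\end{equation}

To see this, cut only the $r$ cells outside a spanning tree of $\mathcal G$, so that the graph stays connected. Cutting an X-cell lowers the cycle rank by $1$. Its weight is at most $1$, and its gap has at most $|\fB|+1\lesssim bL^{-\eta}$ values. Cutting a Y-cell lowers the cycle rank by $2$. Its gap is zero, and its double edge has at most $Mb\leq Mb^2L^{-\eta}$ choices once the outer momenta are given. No cut separates parallel outer edges. So \eqref{basic} gives \eqref{bd2}.

Call a piece \emph{exceptional} if it contains an external edge or a cell of $Z\setminus B$. Call it a \emph{link} if it consists of one new half and one old half, joined by two edges.

\begin{lem}\label{pieces}
A non-exceptional piece has at least one incoming arc. If it has exactly one incoming arc and at most one outgoing arc, then it is a link.
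\end{lem}

\begin{proof}
All degrees in the piece are even, so it has no bridge. Its edges, together with the double edges of the adjacent Y-cells, form a bridgeless subgraph of $H$. The first deletion in this subgraph must therefore be made by a step. The old legs of that step lie outside the subgraph. So it is the step of a cell of $B$ whose new half is in the piece. This proves the first assertion.

Assume now that this cell is the only entry, and that there is at most one exit. Let $U$ be the set of uncut vertices of the piece, and suppose $U\neq\varnothing$. Just after the entry step, what remains of the piece has cycle rank $|U|$.

From then on, an edge of the piece lies on a cycle of the remaining graph exactly when it lies on a cycle of the remaining piece. Indeed, a cycle can leave and return only through the two old legs of the exit. Conversely, the exit cell is intact as long as these legs are present. So the remaining piece changes only through steps at vertices of $U$. These are S-steps, since the piece is not exceptional.

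Just before the last of them, the remaining piece is bridgeless of cycle rank $2$ and has a vertex of degree $3$. It is therefore a theta graph. No vertex of $U$ has degree $2$, because an S-step was taken. So the only possible interior point of the three paths is the old half of the exit. Two of the paths are then single edges, and a Y-step was available. This contradiction shows that $U=\varnothing$.

If there were no exit, the new legs of the entry would be joined to each other. For a Y-cell this gives a melon. For an X-cell it gives a loop, so that $h=0$. But $0\notin\fB$, and ladder vertices have no loops. Hence the piece is a link.
\end{proof}

\begin{proof}[Proof of \eqref{rig1}]
Let $g=r+|Z\setminus B|$. There are $O(g+p)$ exceptional pieces. Summed over all pieces, the in-degree minus one equals $r-1$. By Lemma \ref{pieces}, only $O(g+p)$ pieces have in-degree at least $2$, and hence only $O(g+p)$ have out-degree $0$. The same identity for out-degrees shows that only $O(g+p)$ pieces have out-degree at least $2$. Thus all but $O(g+p)$ pieces are links. It follows that $B$ splits into $O(g+p)$ sequences of cells in which neighbors are joined by links.

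The gap is constant along such a sequence, up to sign. If it is nonzero, then $\fB\neq\varnothing$, so $\gamma=1$, and the sequence is a chain of $H$. Such a chain has at most three vertices. If the gap is zero, the sequence consists of Y-cells and ladder vertices. Unless it is a single cell, it comes from a ladder of $G$ with gap zero. By the construction of $H$ and admissibility, it has at most $q_0+2$ cells. Therefore $|B|\leq C(g+p)$, and Lemma \ref{many} gives $g\geq cV-Cp$.

If $p=1$, then also $g\geq1$. Otherwise $B=Z\neq\varnothing$, and $\mathcal G$ is a tree with at least two leaves. By parity the two external edges lie in the same piece, so some leaf is non-exceptional. This contradicts Lemma \ref{pieces}. Hence $g\geq cV$ when $p=1$.

The geometric mean of \eqref{bd1} and \eqref{bd2} gains $L^{-\eta g/2}$. Summing over the at most $2^V$ sets $B$ completes the proof.
\end{proof}

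\subsection{Proof of Proposition \ref{diagbound}}
Return to the notation of Proposition \ref{reduce}. A directed multigraph with $V$ vertices and labeled external edges arises from at most $4^VV!$ diagrams. There are at most $(C(V_0+p))^{C(V_0+p)}$ reduced multigraphs with $V_0$ vertices. Given $H$ and the lengths $q_i$, there are at most $C^V$ choices for the multigraph of $G$, and $V\leq V_0+2\sum q_i$.

Since $\sum_qC^q/\lceil q/2\rceil!<\infty$, the sum over the $q_i$ costs $C^{V_0}$. Since $V_0\leq(\log L)^3$, all these losses together are at most $L^{C\kappa(V_0+p)}$. Take $\kappa_0$ small. For $p=1$, Propositions \ref{reduce} and \ref{rigid} give the bound
\[
\sum_{V_0\geq1}L^{C\kappa V_0-cV_0}\leq L^{-c/2}.
\]
For general $p$, using both \eqref{rig1} and \eqref{rig2}, the sum over external momenta is at most
\[
L^{dp}\sum_{V_0\geq1}L^{C\kappa(V_0+p)}\min\big(1,L^{Cp-cV_0}\big)\leq L^{dp+C'\kappa p}.
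\]
This proves Proposition \ref{diagbound}, and with it Proposition \ref{key}. \qed

\section{The endgame}\label{secend}

We may assume that $A$ is large. We discard finitely many events of probability $O(L^{-A-1})$. Until Section \ref{subfinal}, the exponent in $L^C$ may depend on $A$, but the one in $L^{C\kappa}$ does not. Note that $\rho^N=O(L^{-\infty})$.

\subsection{Bounds on the approximate solution}
Let $M_*=1+\max_{n\leq N}\|W^{(n)}\|_{L^\infty_{t,x}}$. Bernstein's inequality and the equations for the $W^{(n)}$ give $|\nabla_{t,x}W^{(n)}|\lesssim L^{2\kappa}M_*^3$. Integrating near a maximum point, we find
\[
M_*^{2p-2d-2}\lesssim_p1+L^{2\kappa(d+1)}\sum_{n\leq N}\|W^{(n)}\|^{2p}_{L^{2p}_{t,x}}.
\]
Take $p$ large in terms of $A$ and $\kappa$. By \eqref{key2} and Markov's inequality, we may assume $M_*\leq L^{C\kappa}$. Put
\[
V_1=2|W^\app|^2-2[|W^\app|^2],\qquad V_2=(W^\app)^2.
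\]
Differentiating the equations repeatedly gives
\begin{equation}\label{pot}
|\nabla_{t,x}^jV_1|+|\nabla_{t,x}^jV_2|\lesssim_jK_0^{1+j},\qquad K_0=L^{C\kappa}.
\end{equation}
We now fix $\kappa$ so small that $K_0^2\leq K:=L^{\kappa_0/2}$.

Expand $\cC(a^\app)=z(t,\rho)\cC(a^\app)$ in powers of $\rho$. The terms of degree at most $N$ sum to $\partial_ta^\app$, and the Taylor coefficients of $z$ are bounded. Hence $W^\app$ solves the equation for $W$ up to $O(L^{-\infty})$ in $H^d$. As $\nin$ is Schwartz, we may also assume that $W(0)-W^\app(0)=O(L^{-\infty})$ in $H^d$.

\subsection{The linearized equation}
\begin{prop}\label{linear}
With probability $1-O(L^{-A-1})$, every solution on $[0,\tau_*\Tk]$ of
\[
(i\partial_t-\Delta)v+\alpha\big(V_1v+V_2\overline v-4\,\mathrm{Re}[\overline{W^\app}v]\,W^\app\big)=f,\qquad v(0)=0,
\]
satisfies $\|v\|_{L^\infty H^d}\leq L^C\|f\|_{L^\infty H^d}$.
\end{prop}

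\begin{proof}
It suffices to prove the bound in $L^2$. Indeed, a derivative of $v$ solves the same equation, with additional forcing controlled by lower derivatives of $v$.

\emph{Low frequencies.} In the variables of \eqref{akeq}, the equation reads $\partial_tv=\cM v+\widetilde f$, where $\cM$ is the linearization of $\cC$ at $a^\app$. By \eqref{key3} we may assume that $\|P\cU^{(n)}\|_{\ell^2\to\ell^2}$ is at most $L^C$ in $L^2_{t,s}$, for all $n\leq N$. The formal propagator satisfies the backward equation in $s$. Truncating that equation at degree $N$ gives
\[
\partial_sP\cU^\app(t,s)+P\cU^\app(t,s)\cM(s)=O(L^C\rho^N)
\]
in the same norm, and $\cU^\app(t,t)=1$. Integrating $\partial_s(P\cU^\app(t,s)v(s))$ over $[0,t]$, we obtain
\begin{equation}\label{low}
\|Pv\|_{L^2L^2}\leq L^C\|f\|_{L^\infty L^2}+O(L^{-\infty})\|v\|_{L^\infty L^2}.
\end{equation}

\emph{High frequencies.} Norms are now in $L^2_x$. Since $V_1$ is real and $PW^\app=W^\app$,
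\[
\partial_t\|v\|^2=2\alpha\,\mathrm{Re}\,i\int\overline v\,V_2(1-P)\overline v+O\big(\|v\|(\|f\|+K_0\|Pv\|)\big).
\]
We remove the first term by a normal form. For an operator $Y$, let $\mathcal DY=\partial_tY+i[\Delta,Y]$. By \eqref{pot}, the operator $(\mathcal D^jV_2)\Delta^{-j}(1-P)$ has norm $\lesssim_jK_0(K_0/K)^j$. Define
\[
Y=\sum_{j<J}(-1)^j(\mathcal D^jV_2)(2i\Delta)^{-j-1}(1-P).
\]
Then $\|Y\|\lesssim K_0K^{-2}$. For a large fixed $J$, the sum telescopes to give
\[
\partial_tY+i\Delta Y+iY\Delta=\mathcal DY+2iY\Delta=V_2(1-P)+O(\alpha).
\]
Also $\partial_t\overline v=i\Delta\overline v+O(\alpha K_0\|v\|+\|f\|)$. So the quantity
\[
\mathcal E=\|v\|^2-2\alpha\,\mathrm{Re}\,i\int\overline v\,Y\overline v\sim\|v\|^2
\]
satisfies $\partial_t\mathcal E\lesssim\alpha^2\mathcal E+\mathcal E^{1/2}(\|f\|+K_0\|Pv\|)$. The time interval has length $O(\alpha^{-2})$. Gronwall's inequality therefore gives
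\[
\|v\|_{L^\infty L^2}\leq L^C\big(\|f\|_{L^\infty L^2}+\|Pv\|_{L^2L^2}\big).
\]
Together with \eqref{low}, this proves the proposition.
\end{proof}

\subsection{Proof of Theorems \ref{main} and \ref{main2}}\label{subfinal}
Subtract from $W-W^\app$ the free evolution of its initial value. While the result $v$ has norm at most $1$ in $H^d$, it solves the equation of Proposition \ref{linear} with
\[
\|f\|_{H^d}\leq O(L^{-\infty})+L^C\|v\|_{H^d}^2.
\]
The equation \eqref{nls} is locally well posed in the algebra $H^d$, and higher regularity persists. A continuity argument shows that $W$ exists and is smooth on $[0,\tau_*\Tk]$, and that $\|W-W^\app\|_{H^d}=O(L^{-\infty})$. This holds outside an event of probability at most $L^{-A}$.

On that event, $|a_k(t)|^2\leq\|a(0)\|_{\ell^2}^2$ whenever the solution exists, by conservation of mass. By \eqref{key2} with $p=2$, we have $\E|a_k^\app|^4\leq L^{C_0}$ with $C_0$ independent of $A$. The same bound holds for $\E\|a(0)\|_{\ell^2}^4$. By Cauchy--Schwarz, the event contributes $O(L^{(C_0-A)/2})$ to both second moments.

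Hence $\E|a_k(t)|^2=\E|a^\app_k(t)|^2+o(1)$ uniformly, and \eqref{key1} gives the limit $F_\infty(t,t,k)$. The expansion \eqref{defect} was proved in Section \ref{secreg}. \qed

\appendix
\section{Preliminary lemmas}\label{secapp}

Besides Minkowski's second theorem, we use two results from the geometry of numbers.

\smallskip\noindent
\textbf{Schmidt's bound} \cite{Sch}. For $1\leq j<d$, the number of primitive sublattices of $\Z^d$ of rank $j$ and covolume at most $D$ is $O(D^d)$.

\smallskip\noindent
\textbf{The mean value theorem of Buterus, G\"otze, Hille and Margulis} \cite[Theorem 5.11; Theorem 6.11 in an earlier version]{BGHM}. Let $\mathrm{SL}_2(\R)$ act on $\R^m\times\R^m=\R^2\otimes\R^m$. For a lattice $\Lambda$ in this space, let $\alpha_*(\Lambda)\geq1$ be the largest reciprocal covolume of a sublattice of any rank. If $2/m<\beta\leq1/2$, then
\begin{equation}\label{bghm}
\int_{\mathrm{SO}(2)}\alpha_*(gk\Lambda)^\beta\,dk\lesssim_{\Lambda,\beta}\|g\|^{\beta m-2}\qquad\text{for all }g\in\mathrm{SL}_2(\R).
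\end{equation}
By Minkowski's theorem, a ball of fixed radius contains $O(\alpha_*(\Lambda))$ points of $\Lambda$.

\subsection{The exceptional set $\fZ$}
Let $\nu_L(s)$ be the number of $x\in\Z^d$ with $|x|\leq L$ such that $sQx$ is within $1/L$ of a \emph{nonzero} integer vector. Estimates of the following kind, obtained by averaging in $Q$, appear in \cite{CG2}.

\begin{lem}\label{generic}
There is a null set $\fZ$, containing the rational matrices, such that the following hold for $Q\notin\fZ$, every $\varepsilon>0$ and all large $L$.
\begin{enumerate}
\item $\int_{|s|\leq S}\nu_L(s)\,ds\leq SL^\varepsilon$ for $1\leq S\leq L^d$.
\item $\#\{y\in\Z^d:|y|\leq L,\ |\la h,y\ra|\leq1/S\}\leq L^{d-1+\varepsilon}/S$ for $1\leq S\leq L^{d-2}$ and all $h\in\Z^d$ with $0<|h|\leq L$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $Q$ uniformly from a closed ball of positive definite matrices. For $x\neq0$, the vector $Qx$ has density $O(|x|^{-d})$, supported in a ball of radius $O(|x|)$. After adjusting constants, we may assume that $L$ and $S$ are dyadic. By the Borel--Cantelli lemma, it suffices to show that each bound fails with probability $O(L^{-\varepsilon})$.

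(1) A given $x$ can contribute only if $|sx|\gtrsim1$, and it then does so with probability $O(L^{-d})$. Hence the mean of $\nu_L(s)$ is $O(1)$, and Markov's inequality applies.

(2) Suppose the count exceeds $n_0=L^{d-1+\varepsilon}/S$. Let $E$ be the span of the solutions, let $j\geq1$ be its dimension, and let $D$ be the covolume of $E\cap\Z^d$. Let $v_E$ be the orthogonal projection of $Qh$ to $E$. The solutions are the lattice points of a symmetric convex body in $E$, and they span $E$. Minkowski's second theorem therefore gives
\[
n_0\lesssim D^{-1}\min\Big(L^j,\ \frac{L^{j-1}}{S|v_E|}\Big).
\]
This is impossible for $j=d$. For $j<d$ it forces $D\lesssim L^j/n_0$ and $|v_E|\lesssim L^{j-1}/(SDn_0)$. For given $h$ and $E$, the last event has probability $\lesssim(L^{j-1}/(SDn_0|h|))^j$. Sum over $E$ by Schmidt's bound, and then over $h$. The total is
\[
\lesssim\Big(\frac{L^j}{n_0}\Big)^{d-j}\Big(\frac{L^{j-1}}{Sn_0}\Big)^jL^{d-j}=L^{-d\varepsilon}\Big(\frac S{L^{d-2}}\Big)^{d-j}\leq L^{-d\varepsilon}.\qedhere
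\]
\end{proof}

\subsection{Proof of Proposition \ref{arith}, parts (1) and (2)}
Suppose that $\gamma>1$. Separate the term $x=0$ and the terms with $|uTQx|\leq1/L$. This gives
\[
\Phi(u)\lesssim\la L^{2\gamma}u\ra^{-d}+L^{-d}(1+\nu_L(Tu)).
\]
Since $\theta d>2\gamma$, Lemma \ref{generic}(1) gives both assertions, with $U=\{0\}$.

Suppose that $\gamma=1$. Take $m=2d$, $\beta=\theta/2$, $\widetilde Q=Q\oplus Q$ and $\Lambda=\Z^m\times\widetilde Q\Z^m$. Let $g=\mathrm{diag}(L,L^{-1})$ and $n_u=\left(\begin{smallmatrix}1&u\\0&1\end{smallmatrix}\right)$. Pairs of vectors counted by $\Phi(u)$ give distinct points of $gn_u\Lambda$ in a fixed ball. So $(L^d\Phi(u))^2\lesssim\alpha_*(gn_u\Lambda)$.

For $|u|\leq\tau$, write $n_u=l_uk_u$, where $k_u$ is a rotation through the angle $\arctan u$ and $l_u$ is bounded and lower triangular. The matrix $gl_ug^{-1}$ is bounded, so $\alpha_*(gn_u\Lambda)\lesssim\alpha_*(gk_u\Lambda)$. By \eqref{bghm}, $\int_{|u|\leq\tau}(L^d\Phi)^\theta\lesssim L^{\theta d-2}$. This is (1).

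By (1), the set $\{\Phi\leq\delta\}$ contributes $O(\delta^{1-\theta})$ to $\int L^2\Phi$. Suppose $\Phi(u)>\delta$, and let $a=uQ_{ij}$. Fixing all coordinates of $x$ but one, we find $\gtrsim\delta L$ integers $|l|\leq L$ whose differences satisfy $\|(l-l')a\|\leq2/L$. Two of them differ by some $0<q\lesssim\delta^{-1}$, so $\|qa\|\leq2/L$.

Next choose two of these integers in the same class modulo $q$ and in the same interval of length $L/10$, with difference $qj\gtrsim\delta^2L$. Then $j\|qa\|=\|qja\|\leq2/L$, so $\|qa\|\lesssim_\delta L^{-2}$.

Thus $uQ$ is within $O_\delta(L^{-2})$ of one of finitely many rational matrices, and this finite list does not depend on $L$. For large $L$, only those on the line $\R Q$ can occur. This proves (2).

\subsection{Lattice point counting bounds}
We prove Proposition \ref{arith}(3). For \eqref{c3} and \eqref{c2s}, split the variables into $L^{O(\kappa)}$ boxes of side $L$, with smooth cutoffs. Majorize $\mathbf 1_{[-2,2]}$ by a nonnegative integrable function whose Fourier transform is supported in $[-1,1]$.

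By Poisson summation and \eqref{cover}, each pair of boxes contributes $\lesssim L^{2d}\int_{|u|\leq1}\Phi\lesssim b^2$ to \eqref{c3}. By Weyl differencing and \eqref{cover}, each box contributes
\[
\lesssim L^d\int_{|u|\leq1}\Phi(2u)^{1/2}\,du\lesssim L^{d-\gamma/\theta}
\]
to \eqref{c2s}. The last step uses H\"older's inequality and part (1). Since $\theta<1$, this suffices for small $\eta$ and $\kappa_0$.

For \eqref{c2t}, taking differences reduces the problem to $|T\la h,y\ra|\leq4$. If $\gamma>1$, apply Lemma \ref{generic}(2) at scale $CL^{1+\kappa}$. It gives the bound $L^{d-1+O(\kappa)}/T=bL^{1-\gamma+O(\kappa)}$, so we may take $\fB=\varnothing$.

Finally let $\gamma=1$. Put $v=Qh$, and let $v_i$ be a coordinate of largest modulus, so that $|v_i|\gtrsim1$. The other coordinates of $y$ determine $y_i$ up to $O(1)$ choices. This gives the bound $Mb$.

Let $\fB$ be the set of $h\neq0$ for which the count exceeds $bL^{-\eta}$ for some $\Gamma$. Take $h\in\fB$ and $j\neq i$. If $\kappa_0$ is small in terms of $\eta$, some translate of the $(i,j)$ coordinate plane contains at least $L^{1+\kappa-2\eta}$ solutions. Subtracting two nearby ones gives
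\[
|v_il+v_jl'|\leq4,\qquad l'\neq0,\qquad |l|,|l'|\lesssim L^{2\eta}.
\]
Doing this for every $j\neq i$ places $Qh$ in one of $O(L^{4\eta d})$ tubes of width $O(1)$ and length $O(L^{1+\kappa})$. Hence $|\fB|\lesssim L^{1+\kappa+4\eta d}$. As $d\geq3$, this is at most $bL^{-\eta}$ for small $\eta$. \qed

\end{document}
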